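\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{intro}{Theorem}
\renewcommand{\theintro}{\Alph{intro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\kk}{\Bbbk}\newcommand{\X}{\mathfrak X}\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}\newcommand{\cY}{\mathcal Y}
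\newcommand{\HA}{\mathbf{HA}}\newcommand{\HBM}{\mathsf H^{\mathsf{BM}}}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sExt}{\mathcal Ext}\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Tors}{\operatorname{Tors}}\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Sym}{\operatorname{Sym}}

\title[Topological invariance of nilpotent COHAs]{Topological invariance of nilpotent cohomological Hall algebras of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z$ be a proper curve, with arbitrary singularities, on a smooth complex surface $X$. Diaconescu, Porta, Sala, Schiffmann and Vasserot attached to $(X,Z)$ a nilpotent cohomological Hall algebra, and showed that it is determined by the formal neighborhood of $Z$. We prove that it is determined by the oriented homeomorphism type of the germ $(X,Z)$, even with integer coefficients.

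To do so, we define the algebra for formal surfaces that need not be algebraizable, show that it is locally constant in equisingular families, and join any two formal surfaces of the same topological type by such a family. We also obtain the topological invariance of the integral cohomology rings of $\mathrm{GL}_r$ Hitchin fibers in coprime degree, over arbitrary spectral curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the way in which the nilpotent cohomological Hall algebra (COHA) $\HA_{X,Z}$ depends on the pair $(X,Z)$. Here $X$ is a smooth surface, $Z\subset X$ is a proper curve, and $\HA_{X,Z}$ is the Borel--Moore homology of the stack of coherent sheaves on $X$ that vanish outside $Z$. The algebra was constructed in \cite[Theorem~D]{DPSSV1} for quasi-projective $X$, building on \cite{SS,KV,PS}. By the same theorem, an isomorphism of formal completions $\widehat X_Z\simeq\widehat{X'}_{Z'}$ induces an isomorphism of algebras.

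The algebra has been computed for exceptional curves of Kleinian singularities \cite{DPSSV3}, and \cite{DPSSV2} relates the algebra of a reducible curve to those of its components. Its zero-dimensional part is studied in \cite{MMSV,DPSSV1,He}. In general, however, formal neighborhoods have moduli, often infinitely many, and one would like to know whether the algebra detects them. For smooth $Z$, the introduction of \cite{DPSSV1} predicts that degenerating $X$ to the normal bundle of $Z$ yields a deformation of the algebra.

Similar questions have been studied for related spaces. Chen's preprint \cite{Ch} gives the invariance under equisingular deformation of the cohomology of compactified Jacobians of integral spectral curves. It uses Ng\^o's support theorem, and hence coefficients of characteristic zero. For point counts see \cite{KT,Ob}, and for microsheaves on the global nilpotent cone see \cite{NS}. We do not use these results.

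\subsection{Main results}

We take coefficients in $\Z$ or in a field. The argument has three parts:
\begin{enumerate}
\item defining the algebra for a formal surface, without an ambient variety;
\item proving that it is locally constant in equisingular families;
\item constructing enough such families.
\end{enumerate}
The first part is needed because the families in the third are only formal. A \emph{formal surface} is a regular two-dimensional formal scheme whose reduced scheme $Z$ is a connected projective curve (Definition~\ref{def:formal}).

\begin{intro}[Theorem~\ref{thm:existence}]
Every formal surface $\X$ has a unital associative nilpotent COHA $\HA_\X$. It is the algebra of \cite{DPSSV1} when $\X=\widehat X_Z$ with $X$ quasi-projective.
\end{intro}

In particular, $\HA_{X,Z}$ is defined for a compact curve in any complex analytic surface. A family of formal surfaces is called \emph{equisingular} if its curves have a simultaneous embedded resolution (Definition~\ref{def:equising}).

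\begin{intro}[Theorem~\ref{thm:constancy}]\label{intro:B}
Let $\X\to S$ be an equisingular family of formal surfaces. Every homotopy class of paths from $s$ to $s'$ in $S$ induces an isomorphism of graded topological algebras $\HA_{\X_s}\simeq\HA_{\X_{s'}}$.
\end{intro}

Our main result replaces the formal isomorphism in \cite[Theorem~D]{DPSSV1} by a homeomorphism.

\begin{intro}[Theorem~\ref{thm:main} and Corollary~\ref{cor:homeo}]\label{intro:C}
Let $Z\subset X$ and $Z'\subset X'$ be compact curves, possibly singular and reducible, in smooth complex surfaces. Suppose that an orientation-preserving homeomorphism between neighborhoods of $Z$ and $Z'$ takes $Z$ to $Z'$. Then
\[
\HA_{X,Z}\simeq\HA_{X',Z'}
\]
as graded topological algebras.
\end{intro}

\begin{example}
Two plane curves forming a Zariski pair have isomorphic nilpotent COHAs, although no equisingular family of plane curves joins them. For smooth $Z$, the algebra of $(X,Z)$ is isomorphic to that of the zero section of the normal bundle, so the two ends of the deformation predicted in \cite{DPSSV1} agree. For a smooth curve on a K3 or abelian surface, one obtains the COHA of nilpotent Higgs sheaves of \cite{SS}.
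\end{example}

The proof also applies to moduli spaces of stable sheaves.

\begin{intro}[Theorem~\ref{thm:stable} and Example~\ref{ex:Hitchin}]
Let $L$ be a line bundle of degree at least $\max(1,2g-2)$ on a smooth projective curve of genus $g$. Fix a rank and a degree which are coprime. The integral cohomology ring of a fiber of the $L$-twisted Hitchin map depends only on the topological type of the reduced spectral curve in $\operatorname{Tot}(L)$, with the multiplicities and degrees of its components.
\end{intro}

Theorem~\ref{intro:B} is the hardest step, because the stacks involved are neither smooth, proper nor quasi-compact over $S$. When $Z$ has normal crossings, we stratify until all sheaves in a stratum are locally isomorphic, and compare the stratum with a stack of vector bundles. This is inspired by the Jordan stratification of \cite{Sc}, the local-to-global counts of \cite{Me} and the quasi locally free sheaves of \cite{Dr}. We then descend along blow-ups, with filtrations modeled on the wall-crossing of \cite{NY}. Maulik \cite{Ma} used a reduction to normal crossings by blow-ups for Euler characteristics of spaces of stable pairs.

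\begin{remark}
The algebra is not determined by the topological space $Z$, its intersection form and its arithmetic genus (Proposition~\ref{prop:quartics}). We do not know whether the converse of Theorem~\ref{intro:C} holds. The equivariant and motivic algebras of \cite{DPSSV1} are not treated here.
\end{remark}

\subsection*{Structure of the paper}
In \S\ref{sec:lisse} we set up a notion of local constancy for stacks that are not quasi-compact. The algebra is constructed in \S\ref{sec:formal}. Normal crossings are treated in \S\ref{sec:snc} and blow-ups in \S\ref{sec:blowup}. The invariance theorems are deduced in \S\ref{sec:top}, using families built in Appendix~\ref{app}.

\subsection*{Notation}
We work over $\C$, and the coefficient ring $\kk$ is $\Z$ or a field. The base $S=\Spec A$ is a smooth connected affine variety. Unless called derived, stacks are Artin stacks locally of finite type with affine diagonal. Locally closed substacks carry the reduced structure. Operations on constructible complexes are derived.

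For a coherent sheaf $F$, let $F_{\rm fin}$ be its largest subsheaf of finite length and $\ell(F)$ the length of $F_{\rm fin}$. A sheaf of dimension at most one is \emph{pure} if $\ell(F)=0$.

\section{Lisse stacks}\label{sec:lisse}

This section collects the permanence properties used in all later arguments.

\subsection{Definition and basic properties}
Let $\mathsf D(S)$ be the stable $\infty$-category of bounded above complexes of sheaves of $\kk$-modules on $S^{\rm an}$ with constructible cohomology. Let $\mathsf L(S)$ be the full subcategory of \emph{locally constant} complexes, that is, those with locally constant cohomology. For a stack $f\colon\cY\to S$, put
\[
K(\cY)=\operatorname*{``colim\text{''}}_U\,(f|_U)_!\kk\ \in\Ind\mathsf D(S),
\]
where $U$ runs over the quasi-compact open substacks. This object ignores nilpotents and commutes with restriction to points of $S$.

\begin{definition}
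The stack $\cY$ is \emph{lisse} if $K(\cY)$ lies in the essential image of $\Ind\mathsf L(S)$.
\end{definition}

\begin{lemma}\label{lem:basic}
\leavevmode
\begin{enumerate}
\item A quasi-compact stack is lisse if and only if $f_!\kk$ is locally constant.
\item If two among a stack, an open substack and its complement are lisse, so is the third. Open and closed substacks of lisse stacks are lisse.
\item A filtered union of lisse open substacks is lisse. In particular, $\cY$ is lisse if the level sets of an upper semicontinuous function $\cY\to\N$ are lisse.
\item Smooth projective $S$-schemes, constant stacks $S\times\cY_0$, and products over $S$ of lisse stacks are lisse.
\item Let $\cY'\to\cY$ be a finite universal homeomorphism, or a torsor under a vector bundle stack. Then $\cY'$ is lisse if and only if $\cY$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $\Ind\mathsf L(S)\to\Ind\mathsf D(S)$ is fully faithful, and its image is closed under cones, tensor products, filtered colimits and retracts. In (1), the object $K(\cY)$ is compact, so if $\cY$ is lisse it is a retract of an object of $\mathsf L(S)$. The localization triangles give (2). Part (3) holds because $K$ takes filtered unions of open substacks to colimits. Part (4) follows from Ehresmann's theorem and the K\"unneth formula. In (5), $K(\cY')$ and $K(\cY)$ agree up to a shift on each connected component.
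\end{proof}

The next lemma lets us treat one local isomorphism class of sheaves at a time, without classifying them. Note that $\cL$ is a stack over $\C$, not over $S$.

\begin{lemma}\label{lem:fibers}
Let $f\colon\cY\to S$ be quasi-compact.
\begin{enumerate}
\item Let $e\colon\cY\to\cL$ be a morphism of stacks. If $\cY\times_\cL\Spec\C$ is lisse for every complex point of $\cL$, then $\cY$ is lisse.
\item Let $P\to\cY$ be a torsor under a linear algebraic group $G$. If $P$ is lisse, so is $\cY$. The converse holds if $G$ is the unit group of a finite-dimensional algebra.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $\cL$ is quasi-compact. Let $L_\bullet$ be the \v Cech nerve of a smooth affine atlas. By smooth descent, $f_!\kk$ is a colimit of shifts of the corresponding complexes for $\cY\times_\cL L_n$. Colimits of locally constant complexes on a manifold are locally constant, so we may assume that $\cL$ is an affine scheme.

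Let $\Delta\subset S^{\rm an}$ be a ball. By base change, each cohomology sheaf of $(f,e)_!\kk$ is constant on each $\Delta\times\{l\}$. Over $\Delta\times\cL^{\rm an}$ it is therefore pulled back from $\cL^{\rm an}$ \cite[Proposition~2.7.8]{KS}, and its proper direct image to $\Delta$ is constant. The Leray spectral sequence concludes.

(2) For the first claim, apply (1) to $\cY\to BG$. The unit group of a finite-dimensional algebra is an extension of a product of general linear groups by a unipotent group. A torsor under it is thus a tower of affine bundles and of complements of subbundles in vector bundles. Now use Lemma~\ref{lem:basic}(2) and (5).
\end{proof}

\subsection{Vector bundles on curves}

\begin{lemma}\label{lem:bun}
Let $C\to S$ be a smooth projective family of connected curves. Then $\Bun_m(C/S)$ is a filtered union of quasi-compact lisse open substacks.
\end{lemma}

\begin{proof}
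Fix a degree $d$. The Harder--Narasimhan strata are, up to universal homeomorphism, iterated vector bundle stacks over products of semistable loci. So it suffices to prove, by induction on $m$, that the semistable locus is lisse. Its complement is lisse by induction and Lemma~\ref{lem:basic}(3), applied to twice the area between the Harder--Narasimhan polygon and its chord. By the localization triangle, it remains to see that the actual colimit $f_!\kk$ of $K(\Bun_{m,d})$ is locally constant.

Over a ball $\Delta$, trivialize $C$ topologically as $\Sigma\times\Delta$. The universal bundle gives a map from the homotopy type of $\Bun_{m,d}|_\Delta$ to $\operatorname{Map}_d(\Sigma,BU(m))$. By \cite[\S2]{AB}, this map is an equivalence on each fiber, and the integral homology of the target is free of finite rank in each degree. Pull back a basis $(c_j)$ of its cohomology. The resulting map $f_!f^!\kk\to\bigoplus_j\kk[\deg c_j]$ on $\Delta$ is an isomorphism on stalks. Since $f$ is smooth, $f^!\kk$ is a shift of $\kk$.
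\end{proof}

\section{Nilpotent cohomological Hall algebras of formal surfaces}\label{sec:formal}

Here we construct the Hall product, in a form that varies over $S$.

\subsection{Formal surfaces}

\begin{definition}\label{def:formal}
A \emph{formal surface over $S$} is a noetherian formal $S$-scheme $\X$ with an invertible ideal of definition $I$, such that $Z=V(I)$ is flat and projective over $S$, each fiber $Z_s$ is a connected reduced curve, and the local rings of each $\X_s$ are regular.
\end{definition}

Line bundles on $Z$ lift to $\X$, since coherent $H^2$ vanishes on $Z$. Hence the flat $S$-schemes $mZ=V(I^m)$ are projective. Apart from line bundles, a \emph{sheaf} on $\X$ means a coherent sheaf on some $mZ$.

Let $\sigma$ be a section of $Z$ along which the fibers have constant multiplicity $e$. The blow-up $\pi\colon\widetilde\X\to\X$ along $\sigma$, with exceptional divisor $E$, is a formal surface with curve $\pi^*Z-(e-1)E$.

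\begin{definition}\label{def:equising}
We say that $\X$ has \emph{normal crossings} if $Z$ is a union of smooth families of connected curves, meeting two at a time and transversally along disjoint sections, called \emph{nodes}. We say that $\X$ is \emph{equisingular} if it acquires normal crossings after finitely many blow-ups as above.
\end{definition}

Over a point, every formal surface is equisingular. From now on, $\X$ is assumed equisingular. The non-exceptional components $C_i$ of the resolved curve normalize the irreducible components $Z_i$ of every fiber. The images of the nodes form disjoint sections of $Z$, called \emph{special}. Their complement is the disjoint union of the curves $Z_i^\circ=C_i\smallsetminus\{\text{nodes}\}$.

A sheaf $F$ on a fiber has a support cycle $\beta(F)=\sum\beta_iZ_i$ and a \emph{class} $v(F)=(\beta(F),\chi(F))$. The class is locally constant in flat families. Indeed, it is determined by the numbers $\chi(F\otimes L)$, and line bundles $L$ of all multidegrees exist \'etale locally on $S$.

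\begin{lemma}\label{lem:serre}
On a fiber $\X_s$ there is a line bundle $\omega$ with $\omega\cdot Z_i=2p_a(Z_i)-2-Z_i^2$ such that, for all sheaves $F,G$,
\[
\Ext^k(F,G)^\vee\simeq\Ext^{2-k}(G,F\otimes\omega),\qquad \chi(F,G)=-\beta(F)\cdot\beta(G).
\]
\end{lemma}

\begin{proof}
The curves $W=mZ_s$ are Gorenstein. By adjunction, the line bundles $\omega_W(-W)$ define a line bundle $\omega$ with the stated degrees. Choose $i\colon W\to\X_s$ carrying $F$ and $G$. Then $R\Hom(F,G)=R\Hom_W(Li^*F,G)$, and $Li^*F$ is perfect. Serre duality on $W$ and the identity $i^!F=Li^*F(W)[-1]$ give the first formula. The second is additive in $F$. It holds for skyscraper sheaves and for $\cO_{Z_i}$ by their Koszul resolutions, and these generate the Grothendieck group.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $\cY$ be a reduced stack over $S$ and $G$ a coherent sheaf on $mZ\times_S\cY$.
\begin{enumerate}
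\item The functions $\beta_i(G_y)$ are upper semicontinuous.
\item If they are constant, $\ell(G_y)$ is upper semicontinuous.
\item If $\ell(G_y)$ is constant too, then $G$ is flat over $\cY$ and has a flat quotient with fibers $G_y/(G_y)_{\rm fin}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For flat $G$, the locus $\ell\geq c$ is the image of a relative Quot scheme, hence closed. By flattening, all the functions are constructible, so semicontinuity can be tested over a discrete valuation ring with uniformizer $\varpi$. Let $G'\subset G$ be the $\varpi$-power torsion and $G''=G/G'$. On the closed fiber we have
\[
0\to G'/\varpi G'\to G_0\to G''_0\to0 .
\]
This gives (1). If $\beta$ is constant, the first term has finite length, so $\ell(G_0)=\ell(G'/\varpi G')+\ell(G_0'')$. This gives (2), and shows that $G'=0$ if $\ell$ is constant. In that case $G$ is flat by the valuative criterion.

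Finally, consider the relative Quot scheme of quotients with kernel of length $\ell$. It is proper over $\cY$. Its fibers are single reduced points, because $\Hom((G_y)_{\rm fin},G_y/(G_y)_{\rm fin})=0$. It therefore equals the reduced stack $\cY$.
\end{proof}

\subsection{The Hall product}
A sheaf of class $v=(\beta,n)$ with $\ell\leq d$ is killed by $I^m$ for $m\geq d+\max\beta_i$. Such sheaves form an open substack of the stack of coherent sheaves on $mZ/S$, whose reduction does not depend on this $m$. Let $\cM_v$ be the union of these reduced stacks over all $d$, and $\cP_v\subset\cM_v$ the open substack of pure sheaves.

To define the product we follow \cite[\S5]{DPSSV1} and \cite{PS}. For a bounded derived affine scheme $S'$ of finite type over $S$, let $\mathbf M(S')$ be the space of perfect complexes on $\X_{S'}$ whose cohomology is killed by a power of $I$ and whose fibers over closed points are sheaves. For classical $S'$ these are exactly the flat families of sheaves, as $\X$ is flat over $S$ with regular fibers.

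For $F_1,F_2\in\mathbf M(S')$, the complex $R\Hom(F_1,F_2)=R\Gamma(F_1^\vee\otimes F_2)$ has finite Tor-amplitude and commutes with base change, as a finite \v Cech complex shows. Its cohomology is coherent because $mZ$ is proper. It is thus perfect, of amplitude $[0,2]$ by Lemma~\ref{lem:serre}. Extensions $F_2\to F\to F_1$ are classified by the total space of $R\Hom(F_1,F_2)[1]$. We obtain a derived Artin stack
\[
q\colon\cS_{v_1,v_2}\longrightarrow\cM_{v_1}\times_S\cM_{v_2},
\]
with $q$ quasi-smooth, of finite type and of virtual dimension $\beta_1\cdot\beta_2$. Its reduction is that of a relative Quot scheme, so it has a proper representable map $p$ to $\cM_{v_1+v_2}$.

A quasi-smooth morphism $q$ of virtual dimension $d$ has a trace $q_!\kk[2d]\to\kk$, compatible with composition and base change, whose transpose is the virtual pull-back $q^!$ \cite[\S\S3.1--3.2]{Kh}. Pull-back along $p$ followed by the trace gives
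\begin{equation}\label{eq:coproduct}
K(\cM_{v_1+v_2})\longrightarrow K(\cM_{v_1})\otimes K(\cM_{v_2})[-2\beta_1\cdot\beta_2].
\end{equation}

\begin{theorem}\label{thm:existence}
The maps \eqref{eq:coproduct} are coassociative and counital, and they commute with restriction to points of $S$. For $S=\Spec\C$, their transposes $p_*q^!$ make
\[
\HA_\X=\bigoplus_v\ \lim_{U\subset\cM_v}\HBM_\bullet(U;\kk)
\]
a graded topological algebra, where $U$ runs over the quasi-compact open substacks. If $\X=\widehat X_Z$ with $X$ quasi-projective, this is the algebra of \cite{DPSSV1}.
\end{theorem}

\begin{proof}
Consider the derived stack of three-step filtrations with graded pieces in $\cM_{v_1},\cM_{v_2},\cM_{v_3}$. Such a filtration is a pair of successive extensions in two ways. Each way writes the map to $\cM_{v_1}\times_S\cM_{v_2}\times_S\cM_{v_3}$ as a composite of two base changes of the stack of extensions over $\mathbf M\times_S\mathbf M$. By the compatibilities of traces, both iterated coproducts equal the pull-back to this stack followed by its trace. The counit comes from $\cM_0=S$. Compatibility with restriction is base change.

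If $\X=\widehat X_Z$, then $\mathbf M$ is the stack of families on $X$ that vanish outside $Z$. This is the stack used in \cite[\S4.5]{DPSSV1}, and the product there is also $p_*q^!$. The direct sum in that paper runs over connected components, but each nonempty $\cM_v$ is connected. Indeed, splitting extensions connects any sheaf to a sum of skyscraper sheaves and of line bundles on the $C_i$, of any sufficiently negative prescribed degree. The curve $Z$ and the Picard varieties of the $C_i$ are connected.
\end{proof}

For locally closed substacks $\cY_k\subset\cM_{v_k}$, put $\cY_1*\cY_2=q^{-1}(\cY_1\times_S\cY_2)$.

\begin{lemma}\label{lem:ext}
If $\cY_1$ and $\cY_2$ are lisse and $\Ext^2(F_1,F_2)=0$ at all points of $\cY_1\times_S\cY_2$, then $\cY_1*\cY_2$ is lisse.
\end{lemma}

\begin{proof}
It is a vector bundle stack over $\cY_1\times_S\cY_2$.
\end{proof}

\section{Curves with normal crossings}\label{sec:snc}

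This section is devoted to the following result.

\begin{theorem}\label{thm:snc}
If $\X$ has normal crossings, then $\cP_v$ is lisse for every $v$.
\end{theorem}

The proof needs coordinates at moving points, a determinacy lemma, and a description of the sheaves with a given local structure.

\subsection{Moving points}

\begin{construction}\label{constr:T}
Here $\X$ may be any equisingular formal surface. Stratify $\Sym^d(Z/S)$ by the multiplicities at the special sections and the unordered list of multiplicities on each $Z_i^\circ$. The points in the $Z_i^\circ$ are called \emph{moving points}. There are finitely many strata, and the boundary of a stratum lies in strata with fewer moving points.

Each stratum receives a finite bijective map from $\mathrm{Conf}/\mathfrak S$, where $\mathrm{Conf}$ is a product of ordered configuration spaces of the $Z_i^\circ$ and $\mathfrak S$ is a finite group acting freely. The scheme $\mathrm{Conf}$ is lisse: it is the complement, in a smooth projective $S$-scheme, of finitely many closed subschemes whose intersections are all smooth over $S$.

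Pass to the torus torsor over $\mathrm{Conf}$ that trivializes the cotangent and conormal lines of $Z$ at the moving points. Then pass to an affine bundle over it with affine total space (Jouanolou's device). We obtain a smooth affine scheme $T$. By Lemmas~\ref{lem:basic} and~\ref{lem:fibers}, \emph{$T$ is lisse, and a quasi-compact stack over the stratum is lisse if its pull-back to $T$ is.}

The moving points and the special sections give disjoint \emph{marked sections} $p_a$ of $Z_T$. We identify the completion of $\cO_{\X_T}$ along each of them with $\cO(T)[[x,y]]$. At a moving point we lift the trivializations, using that $T$ is affine, so that $Z=\{y=0\}$. At a special section, coordinates exist Zariski locally on $S$, and in the normal crossing case we take the branches to be the axes. Localizing on $S$ is harmless, since the construction is applied only to quasi-compact stacks.
\end{construction}

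\begin{corollary}\label{cor:points}
For any equisingular $\X$, the stack $\cM_{(0,d)}$ is lisse.
\end{corollary}

\begin{proof}
It is quasi-compact and maps to $\Sym^d(Z/S)$. Up to nilpotents, its pull-back to $T$ is the product of $T$ with stacks of $\C[[x,y]]$-modules of given finite lengths.
\end{proof}

\subsection{Finite determinacy}
Put $O=\C[[x,y]]$ and $u=x+y$.

\begin{lemma}\label{lem:det}
Let $M,M'$ be finitely generated pure $O$-modules supported on $xy=0$, and let $c\geq\ell(\Ext^1_O(M,M))$.
\begin{enumerate}
\item If $M[u^{-1}]\simeq M'[u^{-1}]$ and $M/u^{c+1}M\simeq M'/u^{c+1}M'$, then $M\simeq M'$.
\item If $M$ is supported on $y=0$ and $c=0$, then $M$ is a direct sum of modules $O/(y^j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The module $M$ is free over $\C[[u]]$, and $y$ acts by a matrix $\theta$. The resolution of $M$ by $y-\theta$ identifies $\Ext^1_O(M,M)$ with the cokernel of $\Phi(g)=\theta g-g\theta$. Thus the nonzero elementary divisors of $\Phi$ divide $u^c$.

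(1) Choose bases with $\theta'\equiv\theta\bmod u^{c+1}$, and put $\Phi'(g)=\theta'g-g\theta$. The maps $\Phi$ and $\Phi'$ have the same rank and are congruent modulo $u^{c+1}$, so they have the same elementary divisors. Hence an element of $\operatorname{im}\Phi'$ divisible by $u^{c+1}$ lies in $u\operatorname{im}\Phi'$. In particular $\Phi'(1)=\Phi'(ug)$ for some $g$. The invertible matrix $1-ug$ conjugates $\theta$ to $\theta'$.

(2) Here $\theta$ is nilpotent, and $\theta(0)$ lies in the closure of the orbit with the Jordan type of $\theta$ over $\C((u))$. As $\operatorname{coker}\Phi$ is free, the two orbits have the same dimension, so they coincide. Apply (1) with $\theta'=\theta(0)$.
\end{proof}

\subsection{Sheaves with prescribed local structure}
Assume now that $\X$ has normal crossings, and let $I_i$ be the ideal of $Z_i$. At the generic points, a pure sheaf $F$ on a fiber is isomorphic to
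\[
F^{\rm st}=\bigoplus_{i,j}(\cO/I_i^j)^{m_{ij}}
\]
for a unique collection $m=(m_{ij})$, its \emph{generic type}. Put
\[
Q_{ij}=I_i^{j-1}F/I_i^jF,\qquad \overline Q_{ij}=Q_{ij}/(Q_{ij})_{\rm fin},\qquad
V_{ij}(F)=\ker\bigl(\overline Q_{ij}\twoheadrightarrow\overline Q_{i,j+1}\otimes I_i^{-1}\bigr).
\]
Then $V_{ij}(F)$ is a vector bundle of rank $m_{ij}$ on $Z_i$. Together these bundles define a point $V(F)$ of the fiber product $\cB=\prod_{i,j}\Bun_{m_{ij}}(Z_i/S)$ over $S$.

Fix $m$, and a scheme $T$ as in Construction~\ref{constr:T}. The completion of $F^{\rm st}$ along $p_a$ is the base change of an $O$-module $M_a^{\rm st}$. Let $M_a$ be finitely generated pure $O$-modules with $M_a[u^{-1}]\simeq M^{\rm st}_a[u^{-1}]$, and embed $M_a$ in $M_a^{\rm st}$ with finite colength. The sheaf
\[
F^0=\ker\Bigl(F^{\rm st}_T\to\bigoplus_a(M^{\rm st}_a/M_a)\otimes\cO_T\Bigr)
\]
is flat over $T$. It equals $F^{\rm st}_T$ away from the marked sections, and its completion along $p_a$ is the base change of $M_a$. Let $\mathcal F$ be the stack over $T$ of families that are \'etale locally on $Z$ isomorphic to $F^0$.

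\begin{lemma}\label{lem:forms}
\leavevmode
\begin{enumerate}
\item The stack $\mathcal F$ is algebraic and smooth. The preimage under $V\colon\mathcal F\to\cB$ of a quasi-compact lisse open substack $\cB'$ is lisse.
\item Let $F$ be a flat family over a reduced $T$-scheme of finite type. If the completed stalks of its fibers are isomorphic to those of the corresponding fibers of $F^0$, then $F$ belongs to $\mathcal F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $\cA=\mathcal End(F^0)$ and $\cE=\bigoplus_{i,j}\mathcal End(V_{ij}(F^0))$. Let $\mathfrak n$ be the kernel of the natural map $\cA\to\cE$.

Away from the marked sections, $F^0$ is locally pulled back, by an equation $y$ of $Z$, from a finite-dimensional $\C[y]$-module. There $\cA$, $\mathfrak n$ and $\cE$ are the pull-backs of its endomorphism algebra, the radical and the semisimple quotient. Along $p_a$, their completions are base changes of the corresponding objects for $M_a$. It follows that $\cA$ and all $\cA/\mathfrak n^k$ are flat over $T$ and commute with base change. Moreover $\mathfrak n$ is nilpotent, since $\cA$ has no nonzero sections supported on the marked sections. Write $\Tors(-)$ for the stack over $T$ of torsors under the units of a sheaf of algebras. Then $\mathcal F=\Tors(\cA)$ and $\Tors(\cE)=\cB\times_ST$.

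For large $N$, the subalgebra $\cA/\mathfrak n\subset\cE$ contains the ideal $\mathfrak c$ of sections divisible by $u^N$ along every $p_a$. The quotients of $\cA/\mathfrak n$ and $\cE$ by $\mathfrak c$ are constant finite-dimensional algebras over $T$. Let $H\subset G$ be their unit groups. An $(\cA/\mathfrak n)^\times$-torsor is an $\cE^\times$-torsor with a reduction to $H$ of the induced $G$-torsor. Hence
\[
\Tors(\cA/\mathfrak n)=[P/H]\qquad\text{for a $G$-torsor }P\to\cB\times_ST .
\]
This stack is smooth, and its part over $\cB'$ is lisse by both directions of Lemma~\ref{lem:fibers}(2).

For $k\geq1$, the lifts of a torsor from $\cA/\mathfrak n^k$ to $\cA/\mathfrak n^{k+1}$ form a gerbe banded by a twist $J$ of $\mathfrak n^k/\mathfrak n^{k+1}$. The sheaf $J$ is coherent and flat on a relative curve. So $H^2(J)=0$ over an affine base, and $R\Gamma(J)$ is perfect of amplitude $[0,1]$. Thus $\Tors(\cA/\mathfrak n^{k+1})\to\Tors(\cA/\mathfrak n^k)$ is a torsor under a vector bundle stack. This proves (1).

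(2) As its fibers are pure, $F^0$ locally has a free resolution of length one. So $R\mathcal Hom(F^0,F)$ is locally a two-term complex of flat sheaves, and its cokernel $\sExt^1(F^0,F)$ commutes with base change. By hypothesis, the fibers of this cokernel have constant $\beta$ and $\ell$. It is flat by Lemma~\ref{lem:flat}, so $\mathcal Hom(F^0,F)$ also commutes with base change. Finite modules with isomorphic completions are isomorphic, so each fiber of $F$ is locally isomorphic to that of $F^0$. These isomorphisms lift to local maps $F^0\to F$, which are isomorphisms by Nakayama's lemma and flatness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:snc}]
Let $v=(\beta,n)$ and $r=\max\beta_i$. For the universal sheaf $F$ on $\cP_v$, the sheaf
\[
D(F)=\sExt^1(F,F)\oplus\bigoplus_i\bigoplus_{j\leq r}F/I_i^jF
\]
commutes with base change. By Lemmas~\ref{lem:basic}(3) and~\ref{lem:flat}, we may make the following restrictions, in this order.
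\begin{enumerate}
\item Fix the cycles $\beta(F/I_i^jF)$. This fixes the generic type $m$, and hence $\beta(D(F))$.
\item Fix $c=\ell(D(F))$. Now $D(F)$ and the $Q_{ij}$ are flat and commute with base change, and the sheaves $D(F)_{\rm fin}$ form a flat family.
\item Fix the numbers $\ell(Q_{ij})$. Now $V$ is a morphism to $\cB$.
\item Fix the stratum of $\Sym^c(Z/S)$ that contains the cycle of $D(F)_{\rm fin}$.
\item Require that $V(F)$ lie in a quasi-compact lisse open substack $\cB'\subset\cB$. By Lemma~\ref{lem:bun}, these exhaust $\cB$.
\end{enumerate}
The resulting stack $\cY$ is quasi-compact. Indeed, the $V_{ij}$ are bounded. By taking successive extensions, so are the $\overline Q_{ij}$, the $Q_{ij}$ and the $F/I_i^rF$. Finally, $F$ is a subsheaf of fixed class of $\bigoplus_iF/I_i^rF$.

It suffices to show that the pull-back $\cY_T$ is lisse. The element $u$ is a nonzerodivisor on each fiber of the completion $\widehat F_{p_a}$. We therefore have a morphism
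\[
e\colon\cY_T\longrightarrow\cL,\qquad F\longmapsto\bigl(\widehat F_{p_a}/u^{c+1}\widehat F_{p_a}\bigr)_a ,
\]
where $\cL$ is a product of stacks of finite length sheaves on $\mathbb A^2$. Consider the image under $e$ of a sheaf with completed stalks $M_a$. Its automorphism group $\Gamma$ is the unit group of a finite-dimensional algebra. Up to nilpotents, the fiber of $e$ over it is a $\Gamma$-torsor over the reduced locally closed substack $\mathcal W=e^{-1}(B\Gamma)$ of $\cP_v\times_ST$. By Lemma~\ref{lem:fibers}, it remains to show that $\mathcal W$ is lisse.

Form $F^0$ from the $M_a$. A sheaf in $\mathcal W$ has the same completed stalks as $F^0$. This follows from Lemma~\ref{lem:det}(1) at the marked points, and from Lemma~\ref{lem:det}(2) elsewhere. Conversely, conditions (1)--(4) depend only on the completed stalks, so they hold on $\mathcal F$. Since $\mathcal W$ and $\mathcal F$ are reduced, Lemma~\ref{lem:forms}(2) identifies $\mathcal W$ with the open and closed substack $\chi=n$ of $V^{-1}(\cB')\subset\mathcal F$. It is lisse by Lemma~\ref{lem:forms}(1).
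\end{proof}

\section{Blow-ups and local constancy}\label{sec:blowup}

We now pass from normal crossings to arbitrary singularities.

\subsection{Descent along a blow-up}
Let $\pi\colon\widetilde\X\to\X$ be the first blow-up of a resolution as in Definition~\ref{def:equising}, with exceptional divisor $E$.

\begin{proposition}\label{prop:blowup}
If all the stacks $\cP_v(\widetilde\X)$ are lisse, then so are all the stacks $\cP_v(\X)$.
\end{proposition}

Write $\widetilde\cP_v=\cP_v(\widetilde\X)$, and consider the open substacks
\[
\cP'_v=\{G\in\widetilde\cP_v:\Hom(\cO_E,G)=0\},\qquad
\cP''_v=\{G\in\cP'_v:\Hom(G,\cO_E(-1))=0\}.
\]
The proposition follows from the next two lemmas.

\begin{lemma}
For $v=(\beta,n)$, pull-back gives an isomorphism $\cP_v(\X)\simeq\cP''_{(\pi^*\beta,n)}$.
\end{lemma}

\begin{proof}
The functors $L\pi^*$ and $R\pi_*$ preserve perfect complexes and commute with base change, so we may work on a fiber. Recall Orlov's theorem \cite{Or}, in the generality of \cite{BS}: the functor $L\pi^*$ is fully faithful, and its image consists of the perfect complexes $G$ with $R\Hom(G,\cO_E(-1))=0$. We apply it over the local ring of the center. As $\omega|_E=\cO_E(-1)$, Lemma~\ref{lem:serre} gives, for a sheaf $G$,
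\[
\Ext^2(G,\cO_E(-1))=\Hom(\cO_E,G)^\vee,\qquad\chi(G,\cO_E(-1))=-\beta(G)\cdot E .
\]
So a pure sheaf with cycle $\pi^*\beta$ is in the image of $L\pi^*$ exactly when it lies in $\cP''$.

A perfect complex with torsion cohomology is a pure sheaf if and only if it has Tor-amplitude $[-1,0]$. As $\pi$ is surjective, $F$ has this property if and only if $L\pi^*F$ does. In that case $\beta(F)$ is the divisor of the determinant of a local resolution, so $\beta(L\pi^*F)=\pi^*\beta(F)$. Finally $\chi(L\pi^*F)=\chi(F)$.
\end{proof}

\begin{lemma}
If all $\widetilde\cP_v$ are lisse, then all $\cP'_v$ and $\cP''_v$ are lisse.
\end{lemma}

\begin{proof}
Let $N$ be a slope semistable pure sheaf supported on $E$ in a fiber. The map $N(-E)\to N$ vanishes, since its source has larger slope. So $N$ is a sum of copies of some $\cO_E(k)$. Let $\cC^+$ and $\cC^-$ consist of the iterated extensions of the $\cO_E(k)$ with $k\geq0$ and with $k<0$, respectively. Every pure sheaf supported on $E$ has a unique subsheaf in $\cC^+$ with quotient in $\cC^-$.

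The objects of class $a$ form quasi-compact open substacks $\cC^\pm_a\subset\widetilde\cP_a$. Locally on $S$, the completion of $\widetilde\X$ along $E$ is constant, and hence so are these stacks. They are therefore lisse.

Let $G$ be a pure sheaf. Let $G_+$ be the $\cC^+$-part of its largest subsheaf supported on $E$. Let $G_-$ be the $\cC^-$-part of its largest pure quotient supported on $E$. Then $G/G_+\in\cP'$, and $G\in\cP'$ if and only if $G_+=0$. For $G\in\cP'$ we have $\ker(G\to G_-)\in\cP''$, and $G\in\cP''$ if and only if $G_-=0$.

For a sheaf $N$ with $\beta(N)=rE$, put $\lambda(N)=2\chi(N)-r$, so that $\lambda(\cO_E(k))=2k+1$. This additive function is positive on nonzero sheaves of finite length and on nonzero quotients of objects of $\cC^+$. It is negative on nonzero subsheaves of objects of $\cC^-$. It follows that $G_+$ is the unique subsheaf of $G$ with cycle in $\N E$ that maximizes $\lambda$. Likewise, $G_-$ is the unique such quotient that minimizes $\lambda$. By the properness of Quot schemes, the functions
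\[
w_+(G)=\lambda(G_+),\qquad w_-(G)=-\lambda(G_-)
\]
are upper semicontinuous, with values in $\N$. By uniqueness, $p$ gives finite universal homeomorphisms
\[
\coprod_{\lambda(a)=c}\cP'_{v-a}*\cC^+_a\to\{w_+=c\}\subset\widetilde\cP_v,\qquad
\coprod_{\lambda(a)=-c}\cC^-_a*\cP''_{v-a}\to\{w_-=c\}\subset\cP'_v .
\]
Both unions are finite. For $G'\in\cP'$ and $G''\in\cP''$ we have
\begin{align*}
\Ext^2(G',\cO_E(k))&=\Hom(\cO_E(k+1),G')^\vee=0&&(k\geq0),\\
\Ext^2(\cO_E(k),G'')&=\Hom(G'',\cO_E(k-1))^\vee=0&&(k<0).
\end{align*}

Now argue by induction on the multiplicity of $E$ in $v$. For $c>0$, this multiplicity is smaller in $v-a$, so the level sets above are lisse by Lemma~\ref{lem:ext}. By Lemma~\ref{lem:basic}(3), the stacks $\widetilde\cP_v\smallsetminus\cP'_v$ and $\cP'_v\smallsetminus\cP''_v$ are lisse. Lemma~\ref{lem:basic}(2) concludes.
\end{proof}

\subsection{The local constancy theorem}

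\begin{theorem}\label{thm:constancy}
Let $\X$ be an equisingular formal surface over $S$. Then all $\cP_v$ and $\cM_v$ are lisse. Every homotopy class of paths from $s$ to $s'$ in $S^{\rm an}$ induces an isomorphism of graded topological algebras $\HA_{\X_s}\simeq\HA_{\X_{s'}}$.
\end{theorem}

\begin{proof}
The $\cP_v$ are lisse by Theorem~\ref{thm:snc} and Proposition~\ref{prop:blowup}. The level set $\ell=d$ of $\cM_v$ receives a finite universal homeomorphism from $\cP_{v-(0,d)}*\cM_{(0,d)}$. By Lemma~\ref{lem:serre}, $\Ext^2(F_1,F_2)=0$ when $F_1$ is pure and $F_2$ has finite length. So $\cM_v$ is lisse by Corollary~\ref{cor:points} and Lemmas~\ref{lem:ext} and~\ref{lem:basic}(3).

The maps \eqref{eq:coproduct} are thus morphisms in $\Ind\mathsf L(S)$. A path identifies the stalk functors at its ends, as symmetric monoidal functors on $\mathsf L(S)$ and hence on $\Ind\mathsf L(S)$. We obtain equivalences $K(\cM_v(\X_s))\simeq K(\cM_v(\X_{s'}))$ compatible with \eqref{eq:coproduct}. Dualizing termwise gives isomorphisms between the pro-objects $(\HBM_\bullet(U;\kk))_U$, compatible with products and units. Now pass to the limit.
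\end{proof}

\section{Topological invariance}\label{sec:top}

This section combines Theorem~\ref{thm:constancy} with the families of Appendix~\ref{app}.

\subsection{The main theorem}

\begin{definition}
Two formal surfaces over $\C$ have the \emph{same type} if there are bijections between the components of their curves, between their singular points, and between the branches at these points, which preserve:
\begin{enumerate}
\item incidence;
\item the geometric genera and self-intersections of the components;
\item the Puiseux characteristics of the branches and their pairwise intersection multiplicities.
\end{enumerate}
\end{definition}

By the classical theory of plane curves \cite{Wa}, the data in (3) are equivalent to the embedded topological type of the singularity, and also to the combinatorics of its embedded resolution. The following statement is proved in Appendix~\ref{app}.

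\begin{proposition}\label{prop:interpolation}
Two formal surfaces of the same type are fibers of one equisingular formal surface over some $S$, compatibly with the given bijection of components. One can arrange that every $Z_i^\circ\to S$ has a section.
\end{proposition}

\begin{theorem}\label{thm:main}
If $\X$ and $\X'$ have the same type, then $\HA_\X\simeq\HA_{\X'}$ as topological algebras graded by class and homological degree.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:constancy} to the family of Proposition~\ref{prop:interpolation}.
\end{proof}

\begin{corollary}\label{cor:homeo}
Theorem~\ref{intro:C} holds.
\end{corollary}

\begin{proof}
Suppose first that $Z$ is connected. Its thickenings are projective, so the completion of $X$ is a formal surface by GAGA. A homeomorphism of pairs matches singular points, branches and components. It preserves genera and the embedded topological types of the singularities. If it preserves orientation, it also preserves self-intersections. So Theorem~\ref{thm:main} applies.

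In general, the stacks of sheaves and of extensions are products over the connected components of $Z$. Take the tensor product of the equivalences of the objects $K(\cM_v)$ obtained for these components.
\end{proof}

\subsection{Semistable sheaves}
Fix positive integers $h_i$, put $h\cdot\beta=\sum h_i\beta_i$, and define semistability by the slope $\chi/(h\cdot\beta)$.

\begin{theorem}\label{thm:stable}
Let $\X$ be a formal surface over $\C$ with $\omega\cdot Z_i=-\kappa h_i$ for all $i$ and some $\kappa\geq0$. Let $v=(\beta,n)$ with $\beta\neq0$. Then $\HBM_\bullet(\cP_v^{\rm ss};\kk)$ depends only on $h$, $v$ and the type of $\X$. If $n$ and $h\cdot\beta$ are coprime, the same holds for the cohomology ring of the moduli space $M_v$ of stable sheaves.
\end{theorem}

\begin{proof}
Work in the family of Proposition~\ref{prop:interpolation}. The hypothesis holds on all fibers, as it depends only on the type. Tensoring by $\omega$ lowers all slopes by $\kappa$. Hence $\Ext^2(F_1,F_2)=0$ whenever all Harder--Narasimhan slopes of $F_2$ exceed those of $F_1$. By Lemma~\ref{lem:ext} and induction on $h\cdot\beta$, the unstable strata are lisse. Their union is lisse, by the area argument of Lemma~\ref{lem:bun}. As $\cP_v$ is lisse, so is $\cP_v^{\rm ss}$.

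The sections provide a line bundle $H$ of multidegree $h$. In the coprime case, $\cP^{\rm ss}_v$ is a $\mathbb G_m$-gerbe over the reduced relative moduli space $M_v$, which is projective over $S$ \cite{Si}. The line bundles $\det R\Gamma(F)$ and $\det R\Gamma(F\otimes H)$ have coprime weights $n$ and $n+h\cdot\beta$. So there is a line bundle of weight one, and $M_v$ is its $\mathbb G_m$-torsor. By Lemma~\ref{lem:fibers}(2), $M_v$ is lisse. By properness, the restriction $H^\bullet(M_v|_\Delta;\kk)\to H^\bullet(M_v|_s;\kk)$ is then a ring isomorphism for every ball $\Delta$ and every $s\in\Delta$.
\end{proof}

\begin{example}\label{ex:Hitchin}
Let $X=\operatorname{Tot}(L)$ over a curve of genus $g$, with $\deg L\geq\max(1,2g-2)$. A spectral curve $\sum\beta_iZ_i$ is connected. Let $h_i$ be the degree of $Z_i$ over the base curve. The hypothesis holds with $\kappa=\deg L-2g+2$, and $M_v$ is the reduced Hitchin fiber. The theorem also applies to curves on K3 surfaces, and to curves on del Pezzo surfaces with the anticanonical polarization.
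\end{example}

\subsection{The embedding matters}
The plane quartics $(yz-x^2)^2=xy^3$ and $y^3z=x^4$ are rational. Each has one singular point, of type $A_6$ and $E_6$ respectively. Both are homeomorphic to a sphere, with self-intersection $16$ and arithmetic genus $3$.

\begin{proposition}\label{prop:quartics}
For $\kk=\mathbb Q$, the nilpotent COHAs of these two curves are not isomorphic as graded topological algebras.
\end{proposition}

\begin{proof}
Let $v=([Z],n)$. Then $\cP_v=\overline J\times B\mathbb G_m$, where $\overline J$ is the compactified Jacobian. For a rational curve with a single singularity $x^a=y^b$, with $a,b$ coprime, $\overline J$ is universally homeomorphic to a variety paved by $\frac1{a+b}\binom{a+b}a$ affine spaces \cite{LS,Be}. So $\HBM_{-2}(\cP_v)$ has dimension $4$ for $A_6$ and $5$ for $E_6$.

The space $\HBM_\bullet(\cP_v)$ is spanned by classes of closed substacks, capped with powers of the Chern class of a determinant line bundle. These extend to $\cM_v$, so the restriction $\rho\colon\HA_v\to\HBM_\bullet(\cP_v)$ is surjective for all $n$.

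The products in $\HA_{v-(0,d)}\cdot\HA_{(0,d)}$ come from classes on the closed substack $\ell\geq d$. On the stratum $\ell=d$, these classes span the homology, by the surjectivity of $\rho$ and the description of the stratum as $\cP_{v-(0,d)}*\cM_{(0,d)}$. By the localization sequences, $\ker\rho$ is the closed span of these products for $d>0$. Hence the graded topological algebra determines $\HBM_\bullet(\cP_v)$.
\end{proof}

\appendix

\section{Interpolation of formal surfaces}\label{app}

We prove Proposition~\ref{prop:interpolation} by describing two formal surfaces $\X_0,\X_1$ of the same type through gluing data, and interpolating these data.

Call \emph{special} the singular points of the curve $Z_\epsilon$ of $\X_\epsilon$, together with one smooth point on each component. Let $C_\epsilon$ be the normalization of $Z_\epsilon$, and $D_\epsilon\subset C_\epsilon$ the set of branches at special points. Let $D'_\epsilon$ consist of $2g+3$ further points on each component of genus $g$. Let $L_\epsilon$ be the pull-back of $I/I^2$ to $C_\epsilon$. Its multidegree depends only on the type.

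\subsection{The normalization}
The pointed curves above have no automorphisms. Together with line bundles of the given multidegree, they are parametrized by a smooth connected quasi-projective variety with a universal family. Multiplying by $\mathbb A^1$ and taking an affine open subset, we find $S=\Spec A$, points $s_0\neq s_1$, and a family $(C,D,D',L)$ with the given fibers at $s_0,s_1$. Put $U=C\smallsetminus D$ and $V=C\smallsetminus D'$. Both are affine.

To \emph{interpolate} means to lift along the surjection $A\to\C\times\C$ given by $s_0,s_1$. We will shrink $S$ finitely many times around $s_0,s_1$, to trivialize line bundles and to impose open conditions that hold at both points. Along each section $b$ of $D$, choose a formal coordinate $t$ on $C$ and a formal generator $w$ of $L$.

\subsection{The singularities}\label{app:sing}
At a special point $p$, choose regular parameters $x,y\in\cO_{\X_\epsilon,p}$, with $x=0$ tangent to no branch. The two germs have embedded resolutions with the same combinatorics, and we blow up $p$ at least once.

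Repeat these blow-ups on $\mathbb A^2_S$, starting from the zero section. Each later center is the intersection of two exceptional curves or a free point on one. In the second case, interpolate its position. On the last surface, each branch is an arc parametrized by $t$ and transversal to an exceptional curve at a free point. Interpolate this point and the coefficients of the parametrization. Shrink $S$ so that the arcs remain transversal, the free points remain free and distinct, and the strict transform of $x=0$ is avoided.

We obtain maps $\nu_b\colon A[[x,y]]\to A[[t]]$. For every $s\in S$, they parametrize the branches of a germ with the same resolution combinatorics. In particular, the multiplicities $n_b$, the conductor exponents $c_b$ and the $\delta$-invariant do not depend on $s$.

A power series over $A$ with the same finite order at all $s$ is a monomial times a unit. This applies to $\nu_b(x)$, so $N_p=\prod_{b\mapsto p}A[[t]]$ is free over $A[[x]]$. Let $f_p$ be the characteristic polynomial of $y$ on $N_p$, and put $R_p=A[[x,y]]/(f_p)$. On each fiber, $f_p$ is a reduced equation of the germ. The determinant of $R_p\to N_p$ over $A[[x]]$ has order $\delta$ on each fiber. Hence this map is injective, and its cokernel is finite and flat over $A$ and killed by $x^\delta$. By Dedekind's formula for the conductor, $\nu_b(\partial_yf_p)$ has order $c_b+n_b-1$ on each fiber. It is therefore a unit of $A((t))$.

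Let $B_0\subset\cO(V)$ be the subalgebra of functions whose expansions lie in the $R_p$. Gluing $\Spec B_0$ to $U$ pinches $C$ to a flat proper curve $Z$ over $S$, with fibers $Z_\epsilon$ at $s_\epsilon$. It is projective, because $D'$ is ample.

\subsection{The thickening}
Since $U_\epsilon$ is smooth and affine, we may identify $\cO_{\X_\epsilon}|_{U_\epsilon}$ with $\prod_{k\geq0}L_\epsilon^k$, inducing the identity on graded pieces. Along a branch $b$, the functions $x,y$ then have expansions
\[
\nu_b(x)+\xi,\qquad\nu_b(y)+\eta,\qquad \xi=\sum_{k\geq1}\xi_kw^k,\quad\eta=\sum_{k\geq1}\eta_kw^k,\quad\xi_k,\eta_k\in\C((t)).
\]
The expansion of any $g\in\cO_{\X_\epsilon,p}$ is given by Taylor's formula
\begin{equation}\label{eq:taylor}
\psi_b(g)=\sum_{i,j\geq0}\nu_b(\partial_x^i\partial_y^jg)\,\frac{\xi^i\eta^j}{i!\,j!}.
\end{equation}
Indeed, the two homomorphisms agree modulo $w$ and on $\C[x,y]$, over which each $\cO_{\X_\epsilon,p}/I^k$ is formally unramified. As $f_p$ generates the completion of $I$, the coefficient
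\[
e_b=\nu_b(\partial_xf_p)\,\xi_1+\nu_b(\partial_yf_p)\,\eta_1
\]
of $w$ in $\psi_b(f_p)$ is a unit of $\C[[t]]$.

Interpolate $e_b$ by a unit of $A[[t]]$. Interpolate all $\xi_k$, and the $\eta_k$ for $k\geq2$, by elements of $A((t))$. Define $\eta_1\in A((t))$ by the last equation. Formula \eqref{eq:taylor} now gives homomorphisms $\psi_b\colon A[[x,y]]\to A((t))[[w]]$ with $\psi_b(f_p)\equiv e_bw\bmod w^2$. Define a ring
\[
B=\ker\Bigl(\prod_{k\geq0}L^k(U\cap V)\times\prod_pA[[x,y]]\longrightarrow\prod_bA((t))[[w]]\Bigr),
\]
where the map is the difference of the expansions and the $\psi_b$.

Filter the three terms by $k$, by powers of $f_p$ and by powers of $w$. All are complete. On the $k$-th graded piece, the map is
\[
L^k(U\cap V)\oplus\bigoplus_pR_pf_p^k\longrightarrow\bigoplus_bA((t))w^k .
\]
It is surjective, because $V$ is affine and $R_p\supset x^\delta N_p$. Its kernel is $J^{\otimes k}$, where $J$ is the invertible $B_0$-module of sections of $L|_V$ whose expansions at each $p$ lie in $R_p\cdot(e_bw)_b$. Thus $B$ is complete, with $\operatorname{gr}B=\bigoplus_kJ^{\otimes k}$. It follows that $B$ is noetherian and flat over $A$, and that its filtration is given by the powers of an invertible ideal.

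Comparing graded pieces shows three things. Over $U\cap V$, the formal scheme $\Spf B$ has structure sheaf $\prod_kL^k$. Its completion along the section $p$ is $\Spf A[[x,y]]$. Its fiber at $s_\epsilon$ is the corresponding open part of $\X_\epsilon$. Gluing $\Spf B$ to $(U,\prod_kL^k)$ therefore gives a formal surface $\X$ over $S$ with fibers $\X_0$ and $\X_1$.

The blow-ups of \S\ref{app:sing} can be performed on $\X$. The multiplicities along their centers are constant, being determined by the combinatorics, and the resulting curve has normal crossings. So $\X$ is equisingular, and $D'$ supplies the required sections. \qed

\end{document}
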